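# Instance-Optimal Private Query Release

Claude

*Autonomous unpublished manuscript*

## Abstract

How many records are needed to answer a given workload of linear queries privately with error $\alpha$? We determine this number for every workload, up to a constant factor in $\alpha$ and a power of $\log(1/\alpha)$ in the number of records. Nothing is lost in the number of queries or the size of the data universe.

For pure differential privacy the result holds in every norm. The gap is $\log^2(1/\alpha)$, and we show that this gap is attained. For concentrated and local differential privacy the result holds for Euclidean error. One geometric quantity governs both models, and a polynomial-time mechanism is near-optimal for every workload. Previous bounds of this generality lost a power of $1/\alpha$, or factors growing with the size of the workload or the universe.

## 1. Introduction

Consider $m$ linear queries on a finite universe, and identify each element of the universe with its vector of answers. This gives a finite set $X\subset\mathbb R^m$. Answering the queries on a dataset $x\in X^n$ means estimating $\bar x=\frac1n\sum_i x_i$. Two datasets are neighbours if they differ in one record. We consider three privacy models, always with $\varepsilon,\rho\le1$.

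* **$\varepsilon$-DP.** The output laws on neighbours have likelihood ratio at most $e^\varepsilon$.
* **$\rho$-zCDP** [7]. Their Rényi divergence of each order $\lambda>1$ is at most $\lambda\rho$.
* **$\varepsilon$-LDP.** Each user sends one message through an $\varepsilon$-DP randomizer, which may depend on earlier messages.

Error is measured in a norm with unit ball $B$, scaled so that $X$ has diameter 1. Let $\mathcal N(A,r)$ be the least number of closed balls of radius $r$ that cover $A$. Put
$$K=\operatorname{conv}X,\qquad H(r)=\ln\mathcal N(K,r).$$
The letters $c,C$ denote positive absolute constants that may change from line to line. Throughout, $0<\alpha\le c$.

### Previous results

Roth [20], extending Blum, Ligett and Roth [6], showed that $\tilde O(\mathrm{fat}_{c\alpha}\log|X|/(\varepsilon\alpha^3))$ records suffice for $\ell_\infty$ error, where $\mathrm{fat}$ is the fat-shattering dimension. He asked for a tight bound capturing all the relevant parameters.

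**Pure privacy.** The exponential mechanism over a net uses $O(H(c\alpha)/(\varepsilon\alpha))$ records. Packing arguments match this for constant $\alpha$, but in general leave a gap of order $1/\alpha$ [7, 21]. For Euclidean error, the mechanisms of [10, 3, 16] are optimal up to polylogarithmic factors in $m$ and $|X|$, and that of [15] is optimal for constant $\alpha$. For worst-case workloads, Fitzsimons [9] recently proved the bound $O(\log m\log|X|/(\varepsilon\alpha^2))$ conjectured by Nikolov and Ullman. An efficient mechanism with the square-root error rate followed [22].

**Concentrated and local privacy.** For Euclidean error, Błasiok, Bun, Nikolov and Steinke [5] determined the sample complexity of every workload up to a factor $\tilde O(1/\alpha)$ under zCDP and $\tilde O(1/\alpha^2)$ under LDP. They called instance optimality with tight dependence on $\alpha$ "a tantalizing open problem". The mechanisms of [16, 14] lose powers of $\log|X|$, which can be polynomial in $m$. Factorization mechanisms are optimal in the central model once $\alpha$ is small enough in terms of the workload [8].

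### New results

Define
$$S(\alpha)=\sup_{r\ge\alpha}\ \frac r\alpha\,H(r).$$

**Theorem 1 (pure privacy, any norm).** Let the error of a mechanism $\mathcal M$ be $\max_x\mathbb E\|\mathcal M(x)-\bar x\|$.

(a) Every $\varepsilon$-DP mechanism with error at most $\alpha$ has $n\ge c\,S(C\alpha)/\varepsilon$.

(b) Such a mechanism exists whenever $n\ge C\,S(c\alpha)\log^2(1/\alpha)/\varepsilon$.

(c) The factor $\log^2(1/\alpha)$ is necessary. For every $\alpha$ there are a norm and a set $X$ such that $S(\beta)\le C/\beta$ for all $\beta$, and yet error $\alpha$ requires $n\ge c\log^2(1/\alpha)/(\varepsilon\alpha)$.

For entropy bounds of the form $H(r)\le Ar^{-p}$ with $p>1$, the logarithms disappear (Corollary 4). The Nikolov–Ullman bound is a special case, and the $\alpha^{-3}$ in Roth's theorem improves to $\alpha^{-2}$.

For the Euclidean norm $|\cdot|$ and a subspace $V$, let $X/V$ be the orthogonal projection of $X$ onto $V^\perp$. Define
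$$T(\alpha)=\sup_{r\ge\alpha}\ \min_V\left[\frac r\alpha\sqrt{\dim V}+\frac{r^2}{\alpha^2}\sqrt{\ln\mathcal N(X/V,r)}\right].$$
The *budget* of a mechanism is $L=\sqrt\rho\,n$ under zCDP and $L=\varepsilon\sqrt n$ under LDP.

**Theorem 2 (concentrated and local privacy, Euclidean norm).** Let the error be $\max_x(\mathbb E|\mathcal M(x)-\bar x|^2)^{1/2}$. The following hold in both models.

(a) Every mechanism with error at most $\alpha$ has $L\ge c\,T(C\alpha)/\log^{12}(1/\alpha)$.

(b) Such a mechanism exists whenever $L\ge C\,T(c\alpha)\log^{5/2}(1/\alpha)$. In the local model it is non-interactive.

(c) Suppose some mechanism, in either model, has error $\alpha$ with budget $L$. Then in both models a polynomial-time mechanism has error $C\alpha$ with any budget of at least $CL\log^{14}(1/\alpha)$. It can be constructed from $X,\alpha,L$ in randomized polynomial time.

Here polynomial time means polynomial in $|X|,m,n,1/\alpha$, with real arithmetic.

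Thus the sample complexities are $\tilde\Theta(T/\sqrt\rho)$ and $\tilde\Theta(T^2/\varepsilon^2)$, which resolves the problem of [5] for Euclidean error. Up to the stated losses, the local complexity of every workload is the square of its concentrated complexity, and sequential interaction does not help.

The pure mechanism is not efficient in general, and the exponents in Theorem 2 are not optimized. We do not characterize $(\varepsilon,\delta)$-DP, or zCDP and LDP in non-Euclidean norms.

## 2. Pure privacy

Let $D=K-K$ and $h(r)=\ln\mathcal N(D,r)$. The set $D\subset B$ is convex and symmetric, and $H(r)\le h(r)\le2H(r/2)$. The means of neighbouring datasets differ by an element of $D/n$.

### 2.1 The halving mechanism

We split the uncertainty about $\bar x$ into two parts. The first is a multiple of $D$ and is halved in each round. The second is a multiple of $B$. It is accepted as error and is never covered by a net. The selection score resembles that of the inverse-sensitivity mechanism [1], and iterative shrinking is familiar from private Gaussian estimation [4].

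**Proposition 3.** Let $\operatorname{diam}X\le1$ and $t_0,\dots,t_{J-1}>0$. If
$$\varepsilon n\ge4\sum_{j<J}2^jh(t_j)+12\cdot2^J,$$
then some $\varepsilon$-DP mechanism has error at most $\sum_{j<J}2^{-j}t_j+6\cdot2^{-J}$.

*Proof.* Put $r_j=\sum_{i<j}2^{-i}t_i$. We construct estimates $y_j$ and aim to maintain
$$\bar x\in y_j+2^{-j}D+r_jB.\tag{I$_j$}$$
Any fixed $y_0\in X$ satisfies $(\mathrm I_0)$.

Let $Z_j$ be the set of centres of a minimal $t_j$-cover of $D$. We may take them of norm at most 2. For $z\in Z_j$ define
$$u(x,z)=\min\Big\{2^{-j-1},\ \inf\{\lambda\ge0:\ \bar x\in y_j+2^{-j}z+\lambda D+r_{j+1}B\}\Big\}.$$
Since $\lambda D+D/n=(\lambda+1/n)D$, this score has sensitivity at most $1/n$. Put
$$\varepsilon_j=\frac{2^{j+2}}n\big(h(t_j)+(J-j)\ln4\big).$$
Choose $z\in Z_j$ with probability proportional to $\exp(-\varepsilon_jn\,u(x,z)/2)$, and set $y_{j+1}=y_j+2^{-j}z$. Output $y_J$.

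Round $j$ is an exponential mechanism and is $\varepsilon_j$-DP. By hypothesis $\sum_j\varepsilon_j\le\varepsilon$, so the whole mechanism is $\varepsilon$-DP.

Suppose $(\mathrm I_j)$ holds. Then some $z$ has score 0, and every $z$ with score below $2^{-j-1}$ yields $(\mathrm I_{j+1})$. So $(\mathrm I_{j+1})$ fails with probability at most
$$|Z_j|\exp(-\varepsilon_jn2^{-j-2})=4^{j-J}.$$
If the first failure is in round $j$, the final error is at most $r_j+2^{-j}+\sum_{i\ge j}2^{1-i}\le r_J+5\cdot2^{-j}$. The expected error is therefore at most
$$r_J+2^{-J}+5\sum_{j<J}2^{-j}4^{j-J}\le r_J+6\cdot2^{-J}.\qquad\blacksquare$$

**Proof of Theorem 1(b).** Take $J=\lceil\log_2(12/\alpha)\rceil$ and $t_j=\frac\alpha6\max\{1,2^j/J\}$. The error in Proposition 3 is at most $\alpha$. By the definition of $S$,
$$2^jh(t_j)\le2^{j+1}H(t_j/2)\le2J\,S(\alpha/12).$$
Also $2^J\le24/\alpha\le CS(\alpha/12)$, because $H(1/3)\ge\ln2$. So $\varepsilon n\ge CJ^2S(\alpha/12)$ suffices. $\blacksquare$

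**Corollary 4.** For each $p>1$ there are $c_p,C_p>0$ with the following property. Suppose $\operatorname{diam}X\le1$, $A\ge1$, and $H(r)\le Ar^{-p}$ for all $r\ge c_p\alpha$. Then $n\ge C_pA/(\varepsilon\alpha^p)$ records suffice for error $\alpha$ under $\varepsilon$-DP.

*Proof.* Fix $\theta\in(1/p,1)$. Use the same $J$ and $t_j=2c_p\alpha2^{\theta j}$. Both sums in Proposition 3 are then bounded by convergent geometric series. $\blacksquare$

Consider $[0,1]$-valued queries and $\ell_\infty$ error. If every point of $K$ is within $r$ of a mean of $s$ records, then $H(r)\le s\ln|X|$. Known bounds on $s$ give the following sample sizes.

| Workload | Source of the bound on $s$ | Records sufficient under $\varepsilon$-DP |
|---|---|---|
| $m$ queries | Hoeffding's inequality | $O\big(\log(2m)\log\lvert X\rvert/(\varepsilon\alpha^2)\big)$, as in [9] |
| Any class | Uniform convergence, as in [20] | $O\big((1+\mathrm{fat}_{c\alpha})\log^2(1/\alpha)\log\lvert X\rvert/(\varepsilon\alpha^2)\big)$ |
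| VC dimension $d\ge2$ | $s=O_d(r^{-2d/(d+1)})$ [12] | $O_d\big(\log\lvert X\rvert/(\varepsilon\alpha^{2d/(d+1)})\big)$ |

### 2.2 Proof of Theorem 1(a)

The usual packing argument [10] controls only the means of actual datasets. We use privacy a second time to pass to their convex hull with constant loss.

Suppose an $\varepsilon$-DP mechanism has error at most $\alpha$. For an integer $R\le n$, padding with a fixed record gives an $\varepsilon$-DP mechanism $\mathcal M_R$ for the mean of $R$ records, with error at most $\eta=\alpha n/R$. Let $A_R$ be the set of these means.

**Two points.** Compare two constant datasets whose means are at distance 1. The triangle inequality and group privacy give $1\le(1+e^{\varepsilon R})\eta$. For $R=\min\{n,\lceil1/\varepsilon\rceil\}$ this gives $\eta\ge1/9$. As $\alpha<1/9$, we must have $R<n$, and so
$$\varepsilon\alpha n\ge1/9.\tag{1}$$

**Packing.** Take a maximal subset of $A_R$ with pairwise distances greater than $4\eta$. The balls of radius $2\eta$ around its points are disjoint. By Markov's inequality and group privacy, each has probability at least $e^{-\varepsilon R}/2$ on any fixed input. Hence
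$$\mathcal N(A_R,4\eta)\le2e^{\varepsilon R}.\tag{2}$$

**The convex hull.** We claim that
$$K\subset A_R+\tfrac14D+2\eta B.\tag{3}$$
Let $v\in K$ be the mean of a distribution $\mu$ on $X$. Draw $x\sim\mu^R$ and let $Y=\mathcal M_R(x)$. Condition on an outcome $Y=y$ at which the likelihood-ratio bounds hold and $\mathbb E[\|\bar x-y\|\mid y]\le\eta$. Then $\mathbb E[\bar x\mid y]$ and some point of $A_R$ are both within $\eta$ of $y$.

The posterior of each $x_i$ has a density $f$ with respect to $\mu$. By privacy, $f$ takes values in an interval $[a,b]$ with $b=ea$. Since $\mathbb E_\mu f=1$, the total variation distance between this posterior and $\mu$ is
$$\mathbb E_\mu(f-1)_+\le\frac{(b-1)(1-a)}{b-a}\le\frac{\sqrt b-\sqrt a}{\sqrt b+\sqrt a}<\frac14 .$$
Thus $v-\mathbb E[\bar x\mid y]\in\frac14D$, which proves (3).

**Recursion.** By (3), $D\subset(A_R-A_R)+\frac12D+4\eta B$. With (2), this gives
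$$h(r/2+12\eta)\le h(r)+2\ln2+2\varepsilon R.$$
For $48\alpha\le r\le1$, take $R=\lceil48\alpha n/r\rceil$. Using (1), we get
$$h(3r/4)\le h(r)+C\varepsilon\alpha n/r.$$
Start from $h(1)=0$ and sum the geometric series. This gives $H(r)\le h(r)\le C\varepsilon\alpha n/r$ for all $r\ge48\alpha$. That is, $S(48\alpha)\le C\varepsilon n$. $\blacksquare$

### 2.3 Proof of Theorem 1(c)

The example is inspired by the recent lower bounds for continual counting [2, 11]. Averaging over a random background dataset goes back to [3].

Let $J=\lfloor\frac12\log_2(1/\alpha)\rfloor$. Index the coordinates by the internal nodes of a complete binary tree, on levels $0,\dots,J-1$. For a leaf $\lambda$, let $a_\lambda$ be $\pm1$ at each ancestor of $\lambda$, according to the direction taken there, and 0 elsewhere. Let $X$ consist of these vectors and 0. With $z^{(j)}$ the part of $z$ on level $j$, set
$$\|z\|=w\sum_j2^{-j}\|z^{(j)}\|_1,$$
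where $w\in[\frac14,\frac12]$ makes the diameter 1.

**Entropy.** On level $j$, every point of $K$ lies in the unit ball of $\ell_1^{2^j}$. Given $i\ge0$, cover each level $j<i$ at radius $4^{j-i}$ and ignore the other levels. This covers $K$ at radius $3\cdot2^{-i}$, with log-cardinality at most $\sum_{j<i}2^j\ln(3\cdot4^{i-j})\le C2^i$. So $H(r)\le C/r$ and $S(\beta)\le C/\beta$.

**Lower bound.** Let $\mathcal M$ be $\varepsilon$-DP with error at most $\alpha$, and put $R=\lceil J/(16\varepsilon)\rceil$. By (1), $n\ge11R2^J$, so we can reserve $11R$ positions for each leaf. Let $x(k)$ have $k_\lambda$ copies of $a_\lambda$ at the start of the block for $\lambda$, and zeros elsewhere.

Draw the entries of $k$ independently and uniformly from $\{0,\dots,10R-1\}$. Draw an independent uniform leaf $\lambda$, and obtain $k'$ by adding $R$ to $k_\lambda$. The laws of $(k,\lambda)$ and $(k',\lambda)$ are within total variation distance $1/10$.

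Say that an output $y$ *detects* $\lambda$ if $y-\overline{x(k)}$ has the same strict sign as $a_\lambda$ at $3J/4$ or more ancestors of $\lambda$. The pair $(k,\mathcal M(x(k)))$ is independent of $\lambda$. By Hoeffding's inequality, $\mathcal M(x(k))$ detects $\lambda$ with probability at most $e^{-J/8}$. By group privacy, $\mathcal M(x(k'))$ detects $\lambda$ with probability at most $e^{1-J/16}<1/2$.

Now suppose $\alpha n\le RJ/40$. Call a node *bad* for a run if the error in that coordinate is at least $R/n$. For the run on $x(k)$, the expected number of bad ancestors of $\lambda$ is at most $4\alpha n/R\le J/10$. So more than $J/4$ are bad with probability at most $0.4$. For the run on $x(k')$, this probability is at most $0.5$.

In the latter run, every ancestor that is not bad has the correct sign. So $\lambda$ is detected with probability at least $1/2$, a contradiction. Hence $\alpha n>J^2/(640\varepsilon)$. $\blacksquare$

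## 3. Concentrated and local privacy

From now on the norm is Euclidean and $\Lambda=\log_2(1/\alpha)$. For a random vector $U$, write $\|U\|_2=(\mathbb E|U|^2)^{1/2}$.

An **$(\alpha,\Theta)$-scheme** gives, for each $r=2^{-j}\in[\alpha,1]$, a subspace $V$ and a finite set $F$ such that
$$X\subset V+F+rB,\qquad \dim V\le\Theta^2(\alpha/r)^2,\qquad \ln|F|\le\Theta^2(\alpha/r)^4 .$$
An $(\alpha,T(\alpha))$-scheme exists by the definition of $T$. Conversely, an $(\alpha,\Theta)$-scheme implies $T(2\alpha)\le2\Theta$, by rounding $r$ down to a power of two. Theorem 2 therefore follows from the next two propositions.

**Proposition 5.** Given an $(\alpha,\Theta)$-scheme and a budget $L\ge\Theta\Lambda^{5/2}$, there are polynomial-time zCDP and non-interactive LDP mechanisms with error at most $C\alpha$.

**Proposition 6.** If a mechanism in either model has budget $L$ and error at most $\alpha$, then a $(C\alpha,CL\Lambda^{23/2})$-scheme exists. It can be found from $X,\alpha,L$ in randomized polynomial time.

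### 3.1 Proof of Proposition 5

We use the chaining mechanism of [5], which builds on the projection mechanism of [16], and add a subspace at each scale.

Let $J=\lfloor\Lambda\rfloor$ and $r_j=2^{-j}$. For $1\le j\le J$, let $(V_j,F_j)$ be the pair for radius $r_j$, and choose $\pi_j(a)\in V_j+F_j$ within $r_j$ of each $a\in X$. Fix $a_0\in X$ and put $\pi_0\equiv a_0$, $V_0=\{0\}$, $F_0=\{a_0\}$. Define
$$u_j=\pi_j-\pi_{j-1},\qquad U_j=V_j+V_{j-1},\qquad G_j=u_j(X)/U_j .$$
Then
$$|u_j(a)|\le3r_j,\qquad \dim U_j\le2\Theta^2(\alpha/r_j)^2,\qquad \ln|G_j|\le2\Theta^2(\alpha/r_j)^4.$$

The concatenation $\phi(a)=\big(u_j(a)/(3r_j\sqrt J)\big)_{j\le J}$ has norm at most 1. In both models we can release the mean of $\phi$ with centred noise that is $(C/L)$-subgaussian in every direction.

* Under zCDP, add Gaussian noise of variance $2/L^2$ to each coordinate.
* Under LDP, use the randomizer of [5]. A user holding $a$ sends a vector $y$ whose density with respect to the standard Gaussian measure is $1+\frac\varepsilon3|\phi(a)|\operatorname{sign}\langle\phi(a),y\rangle$. This is $\varepsilon$-DP and has mean $\frac\varepsilon3\sqrt{2/\pi}\,\phi(a)$. It is $C$-subgaussian because the density is at most 2. Rescale and average the messages.

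We obtain $\bar u_j+Z_j$, where $\bar u_j$ is the dataset mean of $u_j$ and $Z_j$ is $\sigma_j$-subgaussian with $\sigma_j=Cr_j\sqrt J/L$. Let $\hat u_j$ be the projection of this vector onto $U_j+\operatorname{conv}G_j$.

The component in $U_j$ has mean squared error at most $\sigma_j^2\dim U_j$. Let $v$ and $\hat v$ be the components of $\bar u_j$ and $\hat u_j$ in $U_j^\perp$. Since $v\in\operatorname{conv}G_j$, the projection inequality gives $|\hat v-v|^2\le\langle Z_j,\hat v-v\rangle$. The expectation of the right side is at most $\mathbb E\max_{z\in G_j}\langle Z_j,z\rangle$. Therefore
$$\|\hat u_j-\bar u_j\|_2^2\le\sigma_j^2\dim U_j+3r_j\sigma_j\sqrt{2\ln|G_j|}\le C\alpha^2\Big(\frac{J\Theta^2}{L^2}+\frac{\sqrt J\,\Theta}L\Big)\le\frac{C\alpha^2}{J^2}.$$
The output $a_0+\sum_j\hat u_j$ has error at most $C\alpha+r_J\le C\alpha$. $\blacksquare$

### 3.2 What we use about privacy

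Say that $X$ has a **$(t,\eta,\gamma)$-channel** if for each integer $s\le t$ there is a randomized map on $X^s$ with two properties.

* On every input, it estimates the sum of the entries with root-mean-square error at most $\eta$.
* Its output laws on neighbouring inputs have KL divergence at most $\gamma$.

This property passes to $X/V$: choose a preimage for each point and project the output.

**Lemma 7.** A mechanism with budget $L$ and error at most $\alpha$ gives a $(t,C\alpha t,3L^2/t^2)$-channel for every real $t\in[1,\max\{1,L\}]$.

*Proof.* Under zCDP, repeat each entry $w=\lfloor n/t\rfloor\ge n/(2t)$ times and pad with a fixed record. The error for the sum is at most $\alpha n/w\le2\alpha t$. Group privacy [7] bounds the divergence by $\rho w^2\le L^2/t^2$.

Under LDP, give each entry probability $1/t$ and put the remaining probability on a fixed record. Run the protocol on $n$ independent samples from this distribution. The error for the sum is at most $t(\alpha+n^{-1/2})$.

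Changing one entry multiplies the conditional density of each message by a factor within $1\pm(e^\varepsilon-1)/t$. Since KL divergence is at most $\chi^2$ divergence, the chain rule bounds the total divergence by $n(e^\varepsilon-1)^2/t^2\le3L^2/t^2$.

It remains to check that $n^{-1/2}\le C\alpha$. Draw the records independently and uniformly from two points at distance 1. Given the transcript, the records remain independent, and each has variance at least $e/(1+e)^2$. So $\alpha^2\ge c/n$. $\blacksquare$

**Lemma 8.** Suppose $X$ has a $(k,\eta,3)$-channel. Let $v_1,\dots,v_k$ be orthonormal, and let $a_0,\dots,a_k\in X$ satisfy $\langle a_i-a_0,v_i\rangle\ge r$ for all $i\ge 1$. Then $\eta\ge cr\sqrt k$.

*Proof.* This is Assouad's argument. Draw the entries $x_i\in\{a_0,a_i\}$ independently and uniformly. Fix $i$ and condition on the other entries. The two possible sums differ by at least $r$ in direction $v_i$. By the Bretagnolle–Huber inequality, the two output laws have overlap at least $e^{-3}/2$. So the mean squared error in direction $v_i$ is at least $cr^2$. Sum over $i$. $\blacksquare$

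### 3.3 Three tools

Write $\mathsf H$ for Shannon entropy and $I$ for mutual information.

If the entries of the input are independent, a channel reveals at most $t\gamma$ nats. Our hard input will have dependent entries. We handle this by revealing a few entries, as in correlation rounding [19].

**Lemma 9.** Suppose $X$ has a $(t,\eta,\gamma)$-channel. Let $a=(a_1,\dots,a_t)\in X^t$ have any joint law with $\mathsf H(a_i)\le\ell$ for all $i$. Fix signs $s_i\in\{\pm1\}$ and an integer $b\ge1$. Then there is a randomized function $Y$ of $a$ with
$$\Big\|Y-\sum_is_ia_i\Big\|_2\le2b^2\eta,\qquad I(a;Y)\le t\gamma+2t\ell/b .$$

*Proof.* Colour the indices independently and uniformly with colours $1,\dots,b^2$. Let $\varphi_i(p)$ be the entropy of $a_i$ given the other entries of colour at most $p$, averaged over colourings. It is nonincreasing in $p$ and lies in $[0,\ell]$. So some $p\in\{0,\dots,b-1\}$ satisfies
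$$\sum_i\big(\varphi_i(p)-\varphi_i(p+1)\big)\le t\ell/b .$$

Given a colouring, let $\Pi$ be the set of indices of colour at most $p$. Reveal $a_\Pi$. For each remaining colour class $\Gamma$, run the channel separately on its positive and its negative entries, and call the pair of outputs $Y_\Gamma$. Combine these into an estimate $Y$. There are at most $2b^2$ runs, which gives the error bound.

The runs are independent given $a$, so
$$I(a;Y)\le\mathsf H(a_\Pi)+\sum_\Gamma I(a_\Gamma;Y_\Gamma\mid a_\Pi).$$
For $i\in\Gamma$, convexity of KL divergence gives $I(a_i;Y_\Gamma\mid a_{(\Pi\cup\Gamma)\setminus i})\le\gamma$. Hence
$$\begin{aligned}I(a_\Gamma;Y_\Gamma\mid a_\Pi)&\le\sum_{i\in\Gamma}\big[\mathsf H(a_i\mid a_\Pi)-\mathsf H(a_i\mid Y_\Gamma,a_{(\Pi\cup\Gamma)\setminus i})\big]\\&\le|\Gamma|\gamma+\sum_{i\in\Gamma}\big[\mathsf H(a_i\mid a_\Pi)-\mathsf H(a_i\mid a_{(\Pi\cup\Gamma)\setminus i})\big].\end{aligned}$$
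Given that $i$ has colour greater than $p$, the last bracket has expectation $\varphi_i(p)-\varphi_i(p+1)$. Also $\mathbb E\,\mathsf H(a_\Pi)\le t\ell p/b^2\le t\ell/b$. So some colouring satisfies the information bound. $\blacksquare$

**Lemma 10.** If $g$ is a standard Gaussian vector and $U$ is jointly distributed with it, then
$$\mathbb E\langle U,g\rangle\le\|U\|_2\sqrt{2I(U;g)}.$$

*Proof.* Under the product of the marginals, $\exp(\lambda\langle U,g\rangle-\lambda^2|U|^2/2)$ has mean 1. The Donsker–Varadhan inequality gives $\lambda\mathbb E\langle U,g\rangle\le I(U;g)+\lambda^2\|U\|_2^2/2$. Optimize over $\lambda>0$. $\blacksquare$

The third tool is the device behind Pisier's logarithmic bound on $K$-convexity constants [18].

**Lemma 11.** For each integer $d\ge1$ there is a finitely supported random pair $(s,\theta)\in\{\pm1\}\times[-\frac12,\frac12]$ with
$$\mathbb E\,s\theta=\frac1{2d},\qquad|\mathbb E\,s\theta^j|\le2^{-d}\quad(j\ge2).$$

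*Proof.* For polynomials of degree at most $d$, Bernstein's inequality gives $|p'(0)|\le2d\max_{|\theta|\le1/2}|p(\theta)|$. By finite-dimensional duality, $p\mapsto p'(0)/(2d)$ is a convex combination of signed evaluations $p\mapsto s\,p(\theta)$. This gives the first identity, and makes the moments with $2\le j\le d$ vanish. For $j>d$, use $|\theta|\le\frac12$. $\blacksquare$

### 3.4 The main lemma

**Lemma 12.** Let $t\ge1$ and $q\ge2$ be integers, and put $\ell=\ln q$ and $\kappa=2\lceil\log_2(2t)\rceil$. Suppose $X$ has a $(t,\eta,\gamma)$-channel and is covered by $p$ balls of radius $\Delta$, where
$$\gamma\le c\ell/\kappa^2,\qquad\Delta\ge C\kappa^5\eta/\sqrt t .$$
Then there is a subspace $V$ with $\dim V\le t\ell$ such that $X/V$ is covered by $pq$ balls of radius $\Delta/2$.

The idea is as follows. If no such $V$ exists, we find $t$ separated subsets of $X$ that respond to a Gaussian vector $g$ in nearly orthogonal ways. From them we build a signed sum that is short but strongly correlated with $g$. An accurate estimate of this sum must carry much information about $g$, contradicting Lemma 9.

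*Proof.* Partition $X$ into at most $p$ cells, each inside a ball of radius $\Delta$. We write $\|\cdot\|_F$, $\|\cdot\|_*$ and $\|\cdot\|_{op}$ for the Frobenius, nuclear and operator norms.

**Step 1: a greedy procedure.** In rounds $i=1,\dots,t$ we construct matrices $A_i$ with $\|A_i\|_*\le\Delta\sqrt{2\ell}$. Write $M_i=A_1+\dots+A_i$ and $M_0=0$.

At the start of round $i$, the nuclear norm bound shows that $M_{i-1}$ has at most $t\ell$ singular values above $\sqrt2\Delta/\sqrt\ell$. So we can choose a subspace $V_i$ such that the orthogonal projection $P_i$ onto $V_i^\perp$ satisfies
$$\dim V_i\le t\ell,\qquad\|M_{i-1}P_i\|_{op}\le2\Delta/\sqrt\ell.\tag{4}$$
In each cell, take a maximal subset whose images under $P_i$ are pairwise more than $\Delta/2$ apart. If all these subsets have fewer than $q$ points, then $V=V_i$ proves the lemma and we stop.

Otherwise, let $W_i$ consist of $q$ such points from one cell. For a standard Gaussian vector $g$, define
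$$\psi_i(g)=\operatorname*{argmax}_{a\in W_i}\langle a,P_ig\rangle,\qquad f_i=\psi_i-\mathbb E\psi_i,\qquad A_i=\mathbb E\big[f_i(g)g^{\mathsf T}\big].$$
These have four properties.

* $A_i=A_iP_i$, because $f_i$ depends only on $P_ig$.
* $\|A_i\|_F\le\|f_i(g)\|_2\le\Delta$, by Bessel's inequality.
* $\|A_i\|_*=\max_O\mathbb E\langle\psi_i(g),Og\rangle\le\Delta\sqrt{2\ell}$, where $O$ ranges over orthogonal matrices. This is the Gaussian maximal inequality for $q$ points in a ball of radius $\Delta$.
* $\operatorname{tr}A_i=\mathbb E\max_{a\in W_i}\langle P_ia,g\rangle\ge c_0\Delta\sqrt\ell$ for an absolute constant $c_0>0$, by Sudakov's minoration.

Suppose, for a contradiction, that all $t$ rounds are completed. By (4),
$$\langle A_i,M_{i-1}\rangle=\langle A_i,M_{i-1}P_i\rangle\le\|A_i\|_*\|M_{i-1}P_i\|_{op}\le3\Delta^2 .$$
Therefore
$$\|M_t\|_F^2\le7t\Delta^2,\qquad\operatorname{tr}M_t\ge c_0t\Delta\sqrt\ell.\tag{5}$$

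**Step 2: a short sum correlated with $g$.** Let $\omega=(s_i,\theta_i)_{i\le t}$ consist of independent copies of the pair in Lemma 11, with $d=\kappa/2$. Let $g,g_1',\dots,g_t'$ be independent standard Gaussian vectors, independent of $\omega$. Put
$$g_i=\theta_ig+\sqrt{1-\theta_i^2}\,g_i',\qquad a_i=\psi_i(g_i),\qquad\Sigma=\sum_is_if_i(g_i).$$
Let $f_i^{(j)}$ be the degree-$j$ Hermite component of $f_i$. Then $f_i^{(0)}=0$ and $f_i^{(1)}(g)=A_ig$. Mehler's formula gives
$$\mathbb E[s_if_i(g_i)\mid g]=\sum_{j\ge1}\mathbb E[s\theta^j]\,f_i^{(j)}(g)=\frac{A_ig}\kappa+R_i(g).$$
The remainder $R_i$ has only components of degree at least 2, and $\|R_i(g)\|_2\le2^{-d}\Delta\le\Delta/t$.

The summands of $\Sigma$ are independent given $g$. So by (5),
$$\|\Sigma\|_2^2\le t\Delta^2+\Big(\frac{\|M_t\|_F}\kappa+\Delta\Big)^2\le9t\Delta^2,\qquad\mathbb E\langle\Sigma,g\rangle=\frac{\operatorname{tr}M_t}\kappa\ge\frac{c_0t\Delta\sqrt\ell}\kappa.\tag{6}$$

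**Step 3: the contradiction.** Let $b=\lceil(20\kappa/c_0)^2\rceil$. If the constant $c$ in the hypothesis is small enough, then $\gamma\le\ell/b$.

Given $\omega$, each $a_i$ takes at most $q$ values. Apply Lemma 9 for each value of $\omega$, and subtract $\sum_is_i\mathbb E\psi_i$ from the result. This gives an estimate $Y$ of $\Sigma$ with
$$\|Y-\Sigma\|_2\le2b^2\eta=:\xi\Delta\sqrt t .$$
The vector $g$ is independent of $\omega$, and both $Y$ and $\Sigma-Y$ are randomized functions of $(a,\omega)$. Hence
$$I(Y;g)\le I(Y;a\mid\omega)\le3t\ell/b,\qquad I(\Sigma-Y;g)\le\mathsf H(a\mid\omega)\le t\ell .$$
Apply Lemma 10 to $Y$ and to $\Sigma-Y$, and add. Using (6) and dividing by $t\Delta\sqrt\ell$, we obtain
$$\frac{c_0}\kappa\le(3+\xi)\sqrt{6/b}+\sqrt2\,\xi .$$
If the constant $C$ in the hypothesis is large enough, then $\xi\le2b^2/(C\kappa^5)\le\min\{1,c_0/(4\kappa)\}$. Each term on the right is then less than $c_0/(2\kappa)$, a contradiction. $\blacksquare$

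**Computing the cover.** Step 1 is an algorithm, and it never calls the channel. The separated sets are found greedily. The matrices are estimated by sampling $g$. Since $\ell\le\ln|X|$ whenever a set $W_i$ exists, polynomially many samples give every $M_i$ within $\Delta/(4\sqrt\ell)$ in operator norm, with high probability. Let $V_i$ be the span of the right singular vectors of the estimate of $M_{i-1}$ whose singular values exceed $7\Delta/(4\sqrt\ell)$. Weyl's inequality then gives (4).

### 3.5 Proof of Proposition 6

First, $L\ge1$. Otherwise Lemma 7 with $t=1$ and Lemma 8 with $k=r=1$ would bound $\alpha$ below by an absolute constant.

Fix a dyadic radius $r\in[C_0\alpha,1]$ and put $u=r/\alpha$. The constants $C_0$ and $C_1$ below are sufficiently large.

**Case 1: $u^2>C_1L$.** Fix $a_0\in X$ and start from $V=\{0\}$. While some $a\in X$ is farther than $r$ from $a_0+V$, add $a-a_0$ to $V$.

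Suppose this runs for $k\le L$ steps. Apply Lemma 8 to the Gram–Schmidt vectors, using the channel of Lemma 7 with $t=L$. This gives $k\le CL^2/u^2<L/2\le\lfloor L\rfloor$. So the process stops before $\lfloor L\rfloor$ steps, with
$$X\subset V+\{a_0\}+rB,\qquad\dim V\le CL^2/u^2 .$$

**Case 2: $u^2\le C_1L$.** Put
$$t=\max\Big\{1,\Big\lfloor\frac{u^2}{C_1\Lambda^{10}}\Big\rfloor\Big\}.$$
Then $t\le L$. Also $t\le\alpha^{-2}$, so $\kappa=2\lceil\log_2(2t)\rceil\le8\Lambda$. Lemma 7 gives a channel with $\eta=C\alpha t$ and $\gamma=3L^2/t^2$.

The hypothesis on $\Delta$ in Lemma 12 now reads $\Delta\ge C\kappa^5\alpha\sqrt t$. It holds for all $\Delta\ge r$. When $t=1$ this follows from $u\ge C_0$, and otherwise it follows from the choice of $t$.

Let $q$ be the least integer for which $\ell=\ln q$ satisfies the hypothesis on $\gamma$. Since $\gamma\ge3$, we have $\ell\le C\Lambda^2L^2/t^2$.

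Start with one ball of radius 1. Apply Lemma 12 with $\Delta=1,\frac12,\dots,2r$, each time inside the orthogonal complement of the subspaces found so far. There are at most $\Lambda$ applications. We obtain $X\subset V+F+rB$ with
$$\dim V\le\Lambda t\ell\le\frac{C\Lambda^{13}L^2}{u^2},\qquad\ln|F|\le\Lambda\ell\le\frac{C\Lambda^{23}L^2}{u^4},$$
where we used $t\ge u^2/(2C_1\Lambda^{10})$.

Together, the two cases give a $(C_0\alpha,CL\Lambda^{23/2})$-scheme. Both constructions run in polynomial time. This proves Proposition 6 and completes the proof of Theorem 2. $\blacksquare$

The construction never reads the dataset, and its output can be checked. If the optimal budget is unknown, one can try $L=1,2,4,\dots$ until a valid scheme is found.
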